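\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[The dimension of caloric measure]{Gradient systems, partial balayage\\ and the dimension of caloric measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the size of the caloric measure of an arbitrary open subset of $\R^n\times\R$. We prove that it is carried by a set of parabolic Hausdorff dimension at most $n+2-\frac{64(n+1)}{107n+82}$, a number smaller than $n+1.402$. Thus the gap to the dimension of space-time is bounded below independently of $n$. In the opposite direction we construct, for every $n\ge1$, a domain whose caloric measure has dimension larger than $n+1$. Hence the Jones--Wolff theorem has no counterpart for the heat equation, even in one space variable.
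\end{abstract}

\maketitle

\section{Introduction}

The study of the dimension of harmonic measure began in the plane. Makarov \cite{Ma} proved that this dimension equals $1$ for simply connected domains, and Jones and Wolff \cite{JW} proved that it never exceeds $1$. Let $b_n$ be the largest number such that the harmonic measure of every domain in $\R^n$ has Hausdorff dimension at most $n-b_n$. Then $b_1=b_2=1$. For $n\ge3$, Bourgain \cite{Bo} showed that $b_n>0$, while the snowflakes of Wolff \cite{Wo} show that $b_n<1$. The first explicit lower bounds for $b_n$ were very small (see \cite{BG2}, \cite{ABG}). Quite recently the bound $b_n\ge2/3$ was obtained in \cite{Gap}, and Badger and Jain \cite{BJ} proved that $b_n>1-e^{-2}$. In particular the value $1/(n-1)$, proposed by Bishop \cite{Bi} and Jones, is not the right one.

Much less is known for the heat equation. Here harmonic measure is replaced by caloric measure, and dimensions are computed in the parabolic metric. In this metric $\R^n\times\R$ has dimension $n+2$ and a smooth lateral boundary has dimension $n+1$. By a theorem of Taylor and Watson \cite{TW}, caloric measure does not charge sets of dimension less than $n$. Badger and Genschaw \cite{BG1} proved the analogue of Bourgain's theorem: caloric measure has dimension at most $n+2-\beta_n$, where the best constant $\beta_n$ satisfies
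$$0<\beta_n\le b_n .$$
Their lower bound depends on $n$ and has no numerical value. The second inequality shows that $\beta_n<1$ for $n\ge3$, but it cannot transfer the recent lower bounds for $b_n$ to $\beta_n$. To our knowledge, two basic questions have remained open. Does $\beta_n$ stay away from zero as $n$ grows? Is $\beta_n=1$ for $n=1$ or $n=2$, as for the Laplacian?

The purpose of this paper is to answer both questions. The answer to the first is yes, with $\beta_n>0.598$ for all $n$, and the answer to the second is no. We do not determine the exact value of $\beta_n$.

\section{Statement of the results}

We begin by fixing the setting, for which \cite{Do} and \cite{BG1} are general references. Then we state the two main theorems.

Points of $\R^n\times\R$ are written $X=(x,t)$, and $\|X\|=(|x|^2+|t|)^{1/2}$. Balls $B(X,r)$, Hausdorff measures and dimensions refer to the metric $\|X-Y\|$. The Lebesgue measure of $E$ is denoted by $|E|$, and integrals written without a measure are Lebesgue integrals in space-time. The symbols $\nabla$, $\nabla^2$, $\Delta$ act on the space variables. Set
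$$\LL=\Delta-\partial_t,\qquad \LL^*=\Delta+\partial_t,\qquad
\Gamma(x,t)=(4\pi t)^{-n/2}e^{-|x|^2/4t}\quad(t>0),$$
and $\Gamma(x,t)=0$ for $t\le0$.

Let $\Omega\subset\R^n\times\R$ be an open set containing the origin. Let $W_t$ be the Brownian motion with generator $\Delta$ started at $0$. Put $Z_t=(W_t,t)$ and $\tau=\inf\{t>0: Z_t\notin\Omega\}$. The \emph{caloric measure} of $\Omega$ is
$$\omega(E)=\mathbb P(\tau<\infty,\ Z_\tau\in E).$$
It is carried by $\partial\Omega\cap\{t>0\}$. The usual convention has an arbitrary pole and lets time run backwards. It differs from ours by a translation and the reflection $t\mapsto-t$, which are isometries. The \emph{dimension} of $\omega$ is the infimum of the dimensions of the Borel sets carrying it. The number $n+2-\beta_n$ is the supremum of these dimensions over all domains.

\medskip\noindent
\textbf{A. Upper bound for the dimension.} Set
\begin{equation}\label{K}
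K_n=\frac{25(3n+2)}{32(n+1)},\qquad\text{so that}\qquad
\frac{2}{1+K_n}=\frac{64(n+1)}{107n+82}>\frac{64}{107}.
\end{equation}

\begin{theorem}\label{main1}
For every $n\ge1$ and every open set $\Omega$, the caloric measure is carried by a Borel set of dimension at most $n+2-\dfrac{64(n+1)}{107n+82}$.
\end{theorem}

\noindent
\textbf{B. Caloric measures of dimension larger than $n+1$.}

\begin{theorem}\label{main2}
There is an absolute constant $\eta>0$ with the following property. For every $n\ge1$ there is a domain in $\R^n\times\R$ whose caloric measure is nonzero and vanishes on every Borel set of dimension less than $n+1+\eta$.
\end{theorem}

\begin{corollary}
For every $n\ge1$ we have $0.598<\beta_n\le1-\eta$. In particular $\beta_1<b_1$ and $\beta_2<b_2$. In one space variable the supremum of the dimensions of caloric measures lies in the interval $(2,\,2.323)$.
\end{corollary}

For cylindrical domains, Theorem \ref{main1} gives a bound for harmonic measure which is weaker than those of \cite{Gap} and \cite{BJ}. Its content lies in domains that vary arbitrarily with time.

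The proof of Theorem \ref{main1} uses a matrix inequality of a kind familiar from the theory of conjugate harmonic functions. Stein and Weiss \cite{SW} exploited the fact that the Jacobian of a harmonic gradient is symmetric and has trace zero. Anker, Dziuba\'nski and Hejna \cite[Section 6]{ADH}, following \cite{Dz}, treated systems for which these two conditions fail. They keep the defect as a quadratic term in the matrix inequality, and pay for it with a positive term supplied by the operator. A similar situation arises for the spatial gradient of a function $v$ with $\LL v=h$. The defect is now the trace $\Delta v=\partial_tv+h$, and it is paid for by the orthogonality of $\Delta v$ and $\partial_tv$.

Three ingredients are borrowed. The function $v$ is obtained from the Green function by partial balayage (see \cite{GS}), whose use as a dimension-free substitute for the Calder\'on--Zygmund decomposition comes from \cite{OSS} and \cite{SS}. The integration by parts which controls $|\nabla v|^2/v$ in $L^2$ is the one behind the inequality of Lions and Villani \cite{LV}. Finally, measuring dimension by a logarithmic integral goes back to Carleson \cite{Ca} and to \cite{JW}, and Theorem \ref{main2} follows Wolff's strategy \cite{Wo} of repeating at all scales a perturbation which lowers such an integral. Our perturbation is a short interruption of a wall.

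The paper is arranged as follows. In Section \ref{SecGreen} we show that the Green function decays quickly at points where $\omega$ has large dimension. The balayage is constructed in Section \ref{SecBal} and estimated in Section \ref{SecQuad}. Theorem \ref{main1} is deduced in Section \ref{SecLower}. The interrupted wall is studied in Section \ref{SecWall}, and Theorem \ref{main2} is proved in Section \ref{SecUpper}.

\section{Green function and points of large dimension}\label{SecGreen}

\textbf{Green function.} On $\{t>0\}$ set $u=\Gamma-\Gamma*\omega$. By the strong Markov property, $u(\cdot,t)$ is a density of the measure $\mathbb P(W_t\in\cdot\,,\ \tau\ge t)$. The semigroup property gives, for $0<s<t$,
\begin{equation}\label{mean}
u(x,t)=e^{(t-s)\Delta}u(\cdot,s)(x)-\int_{s\le\sigma<t}\Gamma(x-y,t-\sigma)\,d\omega(y,\sigma),
\end{equation}
and the first term on the right decreases to $u(x,t)$ as $s\uparrow t$. Hence $0\le u\le\Gamma$ everywhere, and $u$ increases with $\Omega$.

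The function $u$ is upper semicontinuous, because $\Gamma*\omega$ is lower semicontinuous. It satisfies $\LL u=\omega$ in the sense of distributions, and it is a smooth solution of $\LL u=0$ in $\Omega\cap\{t>0\}$. Since $\mathbb P(\tau=t)=0$ for all but countably many $t$, we have $u=0$ a.e.\ outside $\Omega$.

\smallskip
\textbf{Decay at points of large dimension.}

\begin{lemma}\label{decay}
Let $0<\kappa'<\kappa<2$ and $t_0>0$. Let $E\subset\partial\Omega\cap\{t>t_0\}$ be a compact set such that
\begin{equation}\label{frost}
\omega(B(X,r))\le C_0\,r^{n+\kappa}\qquad\forall\,X\in E,\ \forall\,r>0 .
\end{equation}
Then there is a constant $C$ such that, for $\omega$-a.e.\ $X=(x,t)\in E$,
$$u(Y)\le C\,\|X-Y\|^{\kappa'}\qquad\text{for all }Y=(y,s)\text{ with }t_0\le s\le t .$$
\end{lemma}

\begin{proof}
By homogeneity,
\begin{equation}\label{Gam}
\Gamma(y,s)\le C\,|s|\,\|(y,s)\|^{-n-2}\le C\,\|(y,s)\|^{-n}.
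\end{equation}
Consider $\psi(X)=\int_E\Gamma(Y-X)\,d\omega(Y)$. By \eqref{frost} and \eqref{Gam}, the points with $\|Y-X\|<r$ contribute $O(r^\kappa)$ to this integral, uniformly in $X\in\R^n\times\R$. So $\psi$ is bounded and continuous. It vanishes for large $t$ and satisfies $\LL^*\psi=0$ in $\Omega$. Thus $\psi(Z_{t\wedge\tau})$ is a bounded martingale and $\psi(0)=\int\psi\,d\omega$. By Fubini's theorem this says that $\int_Eu\,d\omega=0$. Hence $u(X)=0$ for $\omega$-a.e.\ $X\in E$.

Fix such a point $X=(x,t)$. By \eqref{mean}, \eqref{frost} and \eqref{Gam}, for $0<\theta<t$,
\begin{equation}\label{gaussmean}
e^{\theta\Delta}u(\cdot,t-\theta)(x)\le C\sum_{j\in\mathbb Z}2^{j\kappa}\min\{1,2^{-2j}\theta\}\le C\,\theta^{\kappa/2}.
\end{equation}
Let $Y\ne X$ be as in the statement and put $\theta=2\|X-Y\|^2$. Since $u$ is bounded for times $\ge t_0$ and $E$ stays away from $\{t=t_0\}$, we may assume that $t-\theta\ge t_0$. Put $f=u(\cdot,t-\theta)$ and $\theta'=s-t+\theta\in[\theta/2,\theta]$. By \eqref{mean}, $u(Y)\le e^{\theta'\Delta}f(y)$. Moreover
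$$\Gamma(y-z,\theta')\le C\,e^{|x-z|/\sqrt\theta}\;\Gamma(x-z,\theta).$$
All moments of $e^{|x-z|/\sqrt\theta}$ with respect to $\Gamma(x-z,\theta)\,dz$ are finite and independent of $x$ and $\theta$. H\"older's inequality with $p=\kappa/\kappa'$, the boundedness of $f$, and \eqref{gaussmean} give
$$u(Y)\le C\big(e^{\theta\Delta}(f^p)(x)\big)^{1/p}\le C\big(e^{\theta\Delta}f(x)\big)^{1/p}\le C\,\theta^{\kappa'/2}.\qedhere$$
\end{proof}

\section{Partial balayage for the heat operator}\label{SecBal}

Fix a strip $\Pi=\R^n\times(t_0,t_1)$ with $0<t_0<t_1<\infty$. Let $A=(4\pi t_0)^{-n/2}$, so that $u\le A$ on $\overline\Pi$. Write
$$u^0(\cdot,t)=e^{(t-t_0)\Delta}u(\cdot,t_0),\qquad Gf(\cdot,t)=\int_{t_0}^te^{(t-s)\Delta}f(\cdot,s)\,ds .$$
If $f$ is bounded, then $Gf$ and $\nabla Gf$ are continuous, and $\partial_tGf$ and $\nabla^2Gf$ belong to $L^p_{\rm loc}$ for every $p<\infty$ (see \cite{Li}).

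\begin{proposition}\label{bal}
For every $\lambda\ge1$ there is a function $v_\lambda$ on $\Pi$ with the following properties, where $D_\lambda=\{v_\lambda>u\}$.

{\rm(a)} $u\le v_\lambda\le A$, and $v_\lambda$ is nonincreasing in $\lambda$.

{\rm(b)} $v_\lambda=u^0-Gh_\lambda$ with $h_\lambda=\lambda\mathbf 1_{D_\lambda}$. In particular $\LL v_\lambda=h_\lambda$. Moreover $|D_\lambda|\le1/\lambda$.

{\rm(c)} Let $X=(x,t)\in\Pi$ and $c\ge0$. If $u(Y)\le c+\frac{\lambda}{2n+1}\|X-Y\|^2$ for all $Y=(y,s)$ with $t_0\le s\le t$, then $v_\lambda(X)\le c$.
\end{proposition}

\begin{proof}
We use penalization. Let $\vartheta_\varepsilon(r)=\min\{r_+/\varepsilon,1\}$ and $N\ge\lambda/\varepsilon$. For bounded Borel functions $f$ on $\Pi$ set
$$\mathcal Tf(\cdot,t)=e^{-N(t-t_0)}u^0(\cdot,t)+\int_{t_0}^te^{-N(t-s)}e^{(t-s)\Delta}\big[Nf-\lambda\vartheta_\varepsilon(f-u)\big](\cdot,s)\,ds .$$
The bracket is a nondecreasing $N$-Lipschitz function of $f$. So $\mathcal T$ preserves order and is a strict contraction in the supremum norm. Its fixed point $v^\varepsilon$ is the unique bounded solution of
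$$v^\varepsilon=u^0-Gh^\varepsilon,\qquad h^\varepsilon=\lambda\vartheta_\varepsilon(v^\varepsilon-u),$$
and does not depend on $N$.

By \eqref{mean}, $u(\cdot,t)\le e^{(t-s)\Delta}u(\cdot,s)$ for $t_0\le s<t$. Averaging over $s$ gives $u\le\mathcal Tu$. Also $\mathcal TA\le A$. Therefore $u\le v^\varepsilon\le A$. For a common $N$, the map $\mathcal T$ decreases when $\lambda$ increases or $\varepsilon$ decreases, and so does $v^\varepsilon$. Set $v_\lambda=\lim_{\varepsilon\to0}v^\varepsilon$. Then (a) holds.

In the situation of (c), the polynomial
$$V(y,s)=c+\varepsilon+\tfrac{\lambda}{2n+1}\big(|y-x|^2+t-s\big)$$
satisfies $V\ge u+\varepsilon$ and $\LL V=\lambda=\lambda\vartheta_\varepsilon(V-u)$ for $t_0\le s\le t$. Thus $\mathcal TV\le V$ for these times, where the formula for $\mathcal T$ is now applied to a function of polynomial growth. It follows that $\mathcal T^ku\le V$ there for all $k$. Hence $v^\varepsilon(X)\le c+\varepsilon$, which proves (c).

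Let $h$ be a weak-$*$ limit point of $h^\varepsilon$ in $L^\infty(\Pi)$. Then $v_\lambda=u^0-Gh$ and $0\le h\le\lambda$. On $D_\lambda$ we have $h^\varepsilon\to\lambda$ pointwise, so $h=\lambda$ a.e.\ there. Recall that the gradient of a Sobolev function vanishes a.e.\ on each of its level sets. So if $f,\partial_tf,\nabla f,\nabla^2f\in L^2_{\rm loc}$, then $\LL f=0$ a.e.\ on $\{f=0\}$. Taking $f=v_\lambda-u$ in $\Omega$, we get $h=0$ a.e.\ on $\Omega\setminus D_\lambda$. Taking $f=v_\lambda$, and using that $u=0$ a.e.\ outside $\Omega$, we get $h=0$ a.e.\ on the rest of $\Pi\setminus D_\lambda$. Finally, integrating $Gh\le u^0$ in $x$ and letting $t\to t_1$ gives $\int_\Pi h\le\int u(x,t_0)\,dx\le1$. This proves (b).
\end{proof}

The sets $D_\lambda$ are open and decrease with $\lambda$. Below, $D_\lambda^c$ means $\Pi\setminus D_\lambda$.

\section{Gradient systems with a defect -- a quadratic estimate}\label{SecQuad}

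\textbf{A matrix inequality.} The next lemma plays the role of the matrix lemma of \cite[Section 6]{ADH}. Here the constants have to be explicit.

\begin{lemma}\label{matrix}
Let $H$ be a real symmetric $n\times n$ matrix, $\nu$ a unit vector, and $\gamma,h\in\R$. Put $m=\tr H$, $a=\langle H\nu,\nu\rangle$, and
$$\Phi=\tfrac25\big(\gamma^2-\gamma(m+2a)\big)+\big(\|H\|_{\rm HS}^2-m^2\big)+\tfrac52\,m(m-h).$$
Let $c_n=\frac{16(n+1)}{25(3n+2)}$. Then $\Phi\ge-c_nK_n^2h^2$. If $h=0$, then $\Phi\ge c_n\gamma^2$.
\end{lemma}

\begin{proof}
Let $B$ be symmetric, and let $H_0,B_0$ be the trace-free parts of $H,B$. Add the inequalities
$$\tr(H_0B_0)\le\|H_0\|_{\rm HS}^2+\tfrac14\|B_0\|_{\rm HS}^2,\qquad
\frac{m\tr B}n\le\Big(\frac1n+\frac32\Big)m^2+\frac{(\tr B)^2}{2n(3n+2)}$$
to obtain
\begin{equation}\label{HB}
\tr(HB)\le\|H\|_{\rm HS}^2+\tfrac32m^2+\tfrac14\Big(\|B\|_{\rm HS}^2-\frac{3(\tr B)^2}{3n+2}\Big).
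\end{equation}
Take $B=\frac25\gamma(I+2\nu\otimes\nu)+\frac52hI$. Then $\Phi=\frac25\gamma^2+\|H\|_{\rm HS}^2+\frac32m^2-\tr(HB)$, and
$$(3n+2)\|B\|_{\rm HS}^2-3(\tr B)^2=\tfrac4{25}(14n+4)\gamma^2+4(n+2)\gamma h+\tfrac{25}2nh^2 .$$
So \eqref{HB} gives
$$(3n+2)\,\Phi\ge\tfrac{16(n+1)}{25}\,\gamma^2-(n+2)\gamma h-\tfrac{25n}8\,h^2 .$$
This proves the assertion for $h=0$. Since $(n+2)^2+8n(n+1)=(3n+2)^2$, the minimum of the right side over $\gamma$ equals
$$-\frac{25(3n+2)^2}{64(n+1)}\,h^2=-(3n+2)\,c_nK_n^2h^2.\qedhere$$
\end{proof}

\textbf{The quadratic estimate.} Define $g=|\nabla u|^2/u$ on $\Pi\cap\Omega\cap\{u>0\}$, and $g=0$ on the rest of $\Pi$. Fix $\chi\in C_c^\infty(\Pi)$ with $0\le\chi\le1$. Put $\zeta=\chi^2$ and $\omega(\zeta)=\int\zeta\,d\omega$. In this section and the next, constants may depend on $n$, $\Pi$ and $\chi$, but not on $\lambda\ge1$ or $\delta\in(0,1]$. We abbreviate
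$$v=v_\lambda,\qquad h=h_\lambda,\qquad \gamma=\frac{|\nabla v|^2}{v+\delta}.$$
On $D_\lambda^c\cap\Omega$ the nonnegative function $v-u$ vanishes, so $\nabla v=\nabla u$ there. Likewise $\nabla v=0$ wherever $v=0$. Thus
\begin{equation}\label{gamg}
\gamma\uparrow g\quad\text{a.e.\ on }D_\lambda^c\text{ as }\delta\downarrow0 .
\end{equation}
Since $v-u$ is bounded and vanishes off $D_\lambda$,
\begin{equation}\label{mass}
\lambda\int_{D_\lambda}\zeta=\omega(\zeta)+\int(v-u)\,\LL^*\zeta=\omega(\zeta)+O(\lambda^{-1}).
\end{equation}
We also have, with norms taken over $\operatorname{supp}\chi$,
\begin{equation}\label{apriori}
\|\nabla v\|_2\le C,\qquad\|\nabla^2v\|_2+\|\partial_tv\|_2\le C\sqrt\lambda .
\end{equation}
The first bound follows by testing $\LL(v^2)\ge2|\nabla v|^2$ against a cutoff function. The second follows from Plancherel's theorem, because $v=u^0-Gh$ and $\|h\|_{L^2(\Pi)}^2\le\lambda$.

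\begin{proposition}\label{quad}
We have $\|\chi\gamma\|_2\le C\sqrt\lambda$ and
\begin{equation}\label{L2}
\int_{D_\lambda^c}\zeta g^2\le K_n^2\,\omega(\zeta)\,\lambda+C\sqrt\lambda .
\end{equation}
\end{proposition}

\begin{proof}
Let $H=\nabla^2v$ and $\nu=\nabla v/|\nabla v|$, with $\nu$ a fixed unit vector where $\nabla v=0$. In the notation of Lemma \ref{matrix}, $m=\Delta v$ and $m-h=\partial_tv$. We use three identities:
\begin{align*}
\int\zeta\big(\gamma^2-\gamma(m+2a)\big)&=\int\gamma\,\langle\nabla v,\nabla\zeta\rangle,\\
\int\zeta\big(\|H\|_{\rm HS}^2-m^2\big)&=\int\big(|\nabla v|^2\Delta\zeta-\langle\nabla^2\zeta\,\nabla v,\nabla v\rangle\big),\\
\int\zeta\,m(m-h)&=\int\big(\tfrac12|\nabla v|^2\,\partial_t\zeta-\partial_tv\,\langle\nabla v,\nabla\zeta\rangle\big).
\end{align*}
The first holds because $\operatorname{div}(\gamma\nabla v)=\gamma(m+2a)-\gamma^2$. The other two are integrations by parts for smooth $v$, and extend to our $v$ by mollification.

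The function $\gamma$ is locally bounded and $|\nabla\zeta|\le C\chi$. So the first identity and \eqref{apriori} give $\|\chi\gamma\|_2^2\le C\sqrt\lambda\,\|\chi\gamma\|_2$, which is the first assertion. All three right sides are therefore $O(\sqrt\lambda)$, and $\int\zeta\,\Phi\le C\sqrt\lambda$. As $h=\lambda\mathbf 1_{D_\lambda}$, Lemma \ref{matrix} yields
$$\int_{D_\lambda^c}\zeta\gamma^2\le K_n^2\lambda^2\int_{D_\lambda}\zeta+C\sqrt\lambda .$$
Now apply \eqref{mass} and \eqref{gamg}.
\end{proof}

\section{Inequality $\beta_n\ge2/(1+K_n)$}\label{SecLower}

The quadratic estimate prevents $v_\lambda$ from being too small on the support of $\omega$.

\begin{proposition}\label{log}
For every $\lambda\ge1$,
$$\int\zeta\,\log\frac{A+1}{v_\lambda}\,d\omega\le K_n\,\omega(\zeta)\log\lambda+C .$$
\end{proposition}

\begin{proof}
\textbf{Step 1. Reduction to the integral of $g$.} Let $\ell=\log\frac{A+1}{v+\delta}\ge0$. The function $\zeta\ell$ is continuous with compact support, and its derivatives entering $\LL^*$ are integrable. By mollification it may be used as a test function in $\LL u=\omega$ and $\LL v=h$. Hence
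$$\int\zeta\ell\,d\omega-\int\zeta\ell h=-\int(v-u)\,\LL^*(\zeta\ell).$$
We have $0\le v-u\le(v+\delta)\mathbf 1_{D_\lambda}$ and $(v+\delta)\LL^*\ell=\gamma-\Delta v-\partial_tv$. So the right side is at most
$$\int_{D_\lambda}\Big(\zeta\,|\Delta v+\partial_tv|+2|\nabla\zeta|\,|\nabla v|+(v+\delta)\,\ell\,|\LL^*\zeta|\Big)\le C,$$
by \eqref{apriori}, $|D_\lambda|\le1/\lambda$, and the Cauchy--Schwarz inequality.

Next, the function $(v+\delta)(\ell+1)$ is bounded uniformly in $\lambda$ and $\delta$, and its image under $\LL$ is $\ell h-\gamma$. Thus $\int\zeta\ell h\le\int\zeta\gamma+C$. By Proposition \ref{quad}, $\int_{D_\lambda}\zeta\gamma\le|D_\lambda|^{1/2}\|\chi\gamma\|_2\le C$. Using \eqref{gamg} and letting $\delta\to0$, we obtain
\begin{equation}\label{step1}
\int\zeta\,\log\frac{A+1}{v_\lambda}\,d\omega\le\int_{D_\lambda^c}\zeta g+C .
\end{equation}

\textbf{Step 2. Integration over the levels.} By \eqref{L2}, $\int_{D_1^c}\zeta g\le C$. For $Y\in D_1\setminus D_\lambda$ set $\sigma(Y)=\sup\{\rho\ge1:Y\in D_\rho\}\in[1,\lambda]$. Since the sets $D_\rho$ are nested,
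$$\sigma=1+\int_1^\lambda\mathbf 1_{D_\rho}\,d\rho,\qquad\frac1\sigma=\frac1\lambda+\int_1^\lambda\mathbf 1_{D_\rho^c}\,\frac{d\rho}{\rho^2}.$$
Hence \eqref{mass} and \eqref{L2} give, respectively,
$$\int_{D_1\setminus D_\lambda}\zeta\sigma\le\omega(\zeta)\log\lambda+C,\qquad
\int_{D_1\setminus D_\lambda}\zeta\,\frac{g^2}\sigma\le K_n^2\,\omega(\zeta)\log\lambda+C .$$
As $2g\le K_n\sigma+g^2/(K_n\sigma)$, we get $\int_{D_\lambda^c}\zeta g\le K_n\,\omega(\zeta)\log\lambda+C$. Together with \eqref{step1}, this proves the proposition.
\end{proof}

\textbf{Proof of Theorem \ref{main1}.} Let $\kappa_n=2K_n/(1+K_n)$, and take $\kappa_n<\kappa'<\kappa<2$. Let $E\subset\partial\Omega\cap\{t>0\}$ be a compact set satisfying \eqref{frost}. We claim that $\omega(E)=0$.

Choose the strip $\Pi$ so that $E\subset\Pi$, and choose $\chi$ equal to $1$ on $E$. Put $p=\kappa'/(2-\kappa')$, so that $p>K_n$. By Young's inequality,
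$$Cr^{\kappa'}\le C'\lambda^{-p}+\frac{\lambda r^2}{2n+1}\qquad\forall\,r\ge0 .$$
So Lemma \ref{decay} and Proposition \ref{bal}(c) show that $v_\lambda\le C'\lambda^{-p}$ at $\omega$-a.e.\ point of $E$. The integrand in Proposition \ref{log} is nonnegative. Dividing by $\log\lambda$ and letting $\lambda\to\infty$, we get $p\,\omega(E)\le K_n\,\omega(\zeta)$. Shrinking the support of $\chi$ to $E$ gives $p\,\omega(E)\le K_n\,\omega(E)$, which proves the claim.

For each $C_0$, the points satisfying the inequality in \eqref{frost} for all $r$ form a closed set. So the claim implies that $\omega$ is carried by the Borel set
$$G_\kappa=\Big\{X:\ \limsup_{r\to0}r^{-n-\kappa}\omega(B(X,r))=\infty\Big\}.$$
By the $5r$-covering lemma, $G_\kappa$ has zero $(n+\kappa)$-dimensional Hausdorff measure. Intersect these sets along a sequence $\kappa\downarrow\kappa_n$. The result carries $\omega$ and has dimension at most $n+\kappa_n=n+2-2/(1+K_n)$. By \eqref{K}, this is the assertion. \qed

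\section{A wall with gaps}\label{SecWall}

From now on $n=1$, until the last paragraph of the paper. A solution or subsolution means a function with $\LL z=0$ or $\LL z\ge0$. When the maximum principle is applied to bounded functions, we ignore finitely many boundary points, since points are polar.

\begin{lemma}\label{half}
Let $0<b\le1$. Let $z$ be a subsolution in $(0,\frac12)\times(0,b)$ with $0\le z\le\mu$, vanishing continuously on $\{0\}\times(0,b)$.

{\rm(a)} We have $z(x,t)\le C\mu\,x/\sqrt t$.

{\rm(b)} If $z$ is a solution and $f(t)=\partial_xz(0+,t)$, then for $0<x\le\frac14$ and $0<\delta\le t,t'<b$,
$$z(x,t)\le x\big(f(t')+C_\delta\,\mu\,(x+|t-t'|)\big).$$
\end{lemma}

\begin{proof}
A solution extends to a solution odd in $x$. Interior derivative estimates then give (b). They also give (a) for $x\le\sqrt t/4$, and (a) is trivial for the other $x$. A subsolution is dominated by the solution with boundary values $0$ on $\{x=0\}$ and $\mu$ elsewhere.
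\end{proof}

\textbf{One gap.} The function $x_+$ solves the heat equation off the wall $\{x=0\}$ and has flux $1$ into the wall. Remove the wall for $-1<t<0$. The solution becomes $x_++w$, where $w$ is even in $x$ and is given by
$$w(x,t)=\begin{cases}
0&\text{if }t\le-1,\\
\int_0^{t+1}\Gamma(x,s)\,ds&\text{if }-1<t\le0,\\
\int_0^\infty\big(\Gamma(|x|-y,t)-\Gamma(|x|+y,t)\big)\,w(y,0)\,dy&\text{if }t>0.
\end{cases}$$
Note that $w(0,0)=\pi^{-1/2}$, and that $\partial_yw(y,0)=-\int_y^\infty\Gamma(y',1)\,dy'$ for $y>0$. The kernel in the last line is at most $C|x|\,y\,t^{-3/2}$. Therefore
\begin{equation}\label{wbound}
0\le w\le1,\qquad w(x,t)\le C\,|x|\,t^{-3/2}\quad(t>0).
\end{equation}
For $t>0$ let $\varphi(t)=\partial_xw(0+,t)$. An integration by parts gives
$$\varphi(t)=2\Gamma(0,t)\,w(0,0)-2\iint_{0<y<y'}\Gamma(y,t)\,\Gamma(y',1)\,dy\,dy'=\frac{\xi-\arctan\xi}\pi,$$
where $\xi=t^{-1/2}$. Put $\varphi(t)=0$ for $t\le0$. Then
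\begin{equation}\label{Lw}
\LL w=\big(2\varphi(t)-\mathbf 1_{(-1,0)}(t)\big)\,\delta_0(x).
\end{equation}
After the gap, the wall receives the flux $1+\varphi$ from the right and the flux $\varphi$ from the left.

\begin{lemma}\label{entropy}
There is $q\in(1,2)$ such that
$$I(q):=\int_0^\infty\big((1+\varphi)^q-1+\varphi^q\big)\,dt<1 .$$
\end{lemma}

\begin{proof}
In the variable $\xi$, the measure $2\varphi\,dt$ has density
$$\frac4{\pi\xi^3}\int_0^\xi\frac{y^2\,dy}{1+y^2}.$$
This is the law of $\xi=\mathbf y/\sqrt{\mathbf u}$, where $\mathbf y$ and $\mathbf u$ are independent, $\mathbf y$ has density $\frac2\pi(1+y^2)^{-1}$ on $(0,\infty)$, and $\mathbf u$ is uniform on $(0,1)$. In particular it is a probability measure, so $I(1)=1$.

The function $\varphi$ behaves like a multiple of $t^{-1/2}$ at $0$ and of $t^{-3/2}$ at infinity. So $I$ is differentiable near $1$, and it suffices to prove that
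$$I'(1)=\int_0^\infty\big((1+\varphi)\log(1+\varphi)+\varphi\log\varphi\big)\,dt<0 .$$
By concavity of the logarithm and the inequality $\log(1+s)\le\sqrt s$,
$$(1+\varphi)\log(1+\varphi)=\int_0^\varphi\big(1+\log(1+s)\big)\,ds\le\varphi\big(1+\sqrt{\varphi/2}\,\big).$$
Comparing derivatives, we find $\pi\varphi\le\xi^3/(3+\xi^2)\le\xi$. Hence
$$2I'(1)\le1+\frac{\mathbb E\sqrt\xi}{\sqrt{2\pi}}+3\,\mathbb E\log\xi-\log\pi-\mathbb E\log(3+\xi^2).$$
We have $\mathbb E\sqrt{\mathbf y}=\sqrt2$ and $\mathbb E\log\mathbf y=0$. By the Poisson formula, $\mathbb E\log(b^2+\mathbf y^2)=2\log(1+b)$ for $b>0$. Thus $\mathbb E\sqrt\xi=\frac43\sqrt2$, $\mathbb E\log\xi=\frac12$, and
$$\mathbb E\log(3+\xi^2)=1+2\,\mathbb E\log\big(1+\sqrt{3\mathbf u}\,\big)\ge1+2\,\mathbb E\sqrt{\mathbf u}=\tfrac73 .$$
The last inequality uses concavity and $1+\sqrt3>e$. Altogether
$$2I'(1)\le\frac16+\frac4{3\sqrt\pi}-\log\pi<-0.2 .\qedhere$$
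\end{proof}

\textbf{Periodic gaps.} Fix $q$ as in Lemma \ref{entropy}. For an integer $P\ge2$ consider the dashed wall
$$\Sigma=\{0\}\times\bigcup_{j\in\mathbb Z}[jP,\,jP+P-1].$$
We place a solid wall behind it, at $x=-P^2$.

\begin{proposition}\label{cell}
There are integers $P,R$ and a number $\theta_0\in(0,1)$ with the following property. Let $z$ be a solution in $\big((-P^2,R)\times(-R^2,P)\big)\setminus\Sigma$ with $0\le z\le x+P^2$. Assume that $z$ vanishes continuously on $\Sigma$, except at the lower endpoints of the dashes. Then
$$\int_0^{P-1}\!\big(|\partial_xz(0+,t)|^q+|\partial_xz(0-,t)|^q\big)\,dt+\int_0^P|\partial_xz(-P^2+,t)|^q\,dt\le\theta_0P .$$
\end{proposition}

\begin{proof}
Let $P$ be large. In this proof the constants do not depend on $P$ or $R$. Set
$$U(x,t)=x_++\alpha\sum_{j\in\mathbb Z}w(x,t-jP).$$
Since $\varphi(t)\le t^{-3/2}$, the sum $\sum_j\varphi(t-jP)$ is $O(P^{-3/2})$ in the gaps, and equals $\varphi(t)+O(P^{-3/2})$ for $0<t<P-1$. By \eqref{Lw}, in the gaps we have
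$$\LL U=\Big(1-\alpha+2\alpha\sum_j\varphi(t-jP)\Big)\delta_0(x).$$
So we can choose $\alpha=1+O(P^{-3/2})$ such that $\LL U\le0$ off $\Sigma$. The function $U$ vanishes in the interior of the dashes. By \eqref{wbound}, $U\le C+C|x|P^{-3/2}$ for $x\le0$.

The function $(z-U)_+$ is a subsolution off $\Sigma$. It is bounded by $P^2$, because $U\ge x_+$, and it vanishes on $\Sigma$ and on $\{x=-P^2\}$. Hence its value at $Y$ is at most $P^2p_R(Y)$. Here $p_R(Y)$ is the probability that Brownian motion, run backwards in time from $Y$, reaches $\{x=R\}$ or $\{t=-R^2\}$ before $\Sigma$.

The path returns to $\{x=0\}$ at arbitrarily late times. After each return it meets $\Sigma$ within two units of time with probability bounded below. So the hitting time of $\Sigma$ is tight, uniformly for $Y$ in a compact set, and $p_R\to0$ locally uniformly as $R\to\infty$. Choose $R>2P^2$ so that
$$z\le U+P^{-2}\qquad\text{for }|x|\le P^2,\ -P^4\le t<P .$$

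Apply Lemma \ref{half}(a) to $(z-U)_+$ on boxes of unit size along the dash. Since $1+t^{-1/2}\le C(1+\varphi)$, we get, for $0<t<P-1$,
$$|\partial_xz(0+,t)|\le1+\varphi+CP^{-3/2}(1+\varphi),\qquad|\partial_xz(0-,t)|\le\varphi+CP^{-3/2}(1+\varphi).$$
As $\varphi\in L^q$, the first integral in the statement is at most $P-1+I(q)+CP^{-1/2}$.

Between the two walls we have $z\le CP^{1/2}$ for $-P^4\le t<P$. Lemma \ref{half}(a), rescaled to boxes of size $P^2$, gives $|\partial_xz(-P^2+,t)|\le CP^{-3/2}$ for $0<t<P$. So the second integral is at most $CP^{-1/2}$. Since $I(q)<1$, for large $P$ the sum is bounded by a number less than $P$ which does not depend on $z$.
\end{proof}

\section{Inequality $\beta_n<1$}\label{SecUpper}

In this section we prove Theorem \ref{main2}. Fix $q,P,R,\theta_0$ as above and a number $\theta\in(\theta_0,1)$. Constants may now depend on these parameters. We shall choose a small number $\delta$ and then a small number $\varepsilon$, subject to
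$$1/\delta\in\mathbb N,\qquad\delta/\varepsilon\in P\,\mathbb N,\qquad(P^2+R)\,\varepsilon\le\tfrac18,\qquad R^2\varepsilon^2\le\delta .$$

\textbf{Step 1. The construction.} Let $r_k=\varepsilon^k$. A \emph{$k$-segment} is a set $\{jr_k\}\times[ir_k^2,(i+1)r_k^2]$ with $i,j\in\mathbb Z$. The \emph{children} of a $k$-segment $S=\{x\}\times J$ are the following $(k+1)$-segments:
\begin{itemize}
\item all those contained in $S$;
\item those contained in $\{x\pm P^2r_{k+1}\}\times J$ whose time interval is not of the form $[(jP-1)r_{k+1}^2,\,jPr_{k+1}^2]$.
\end{itemize}
Thus we keep $S$ and add a dashed wall on each side of it.

Let $\mathcal S_0$ consist of the segment $\{0\}\times[3,4]$, and let $\mathcal S_{k+1}$ consist of the children of the members of $\mathcal S_k$. The unions $F_k$ of these families increase. Let $F$ be the closure of $\bigcup_kF_k$, and let $\Omega$ be the component of $\R^2\setminus F$ containing the origin. Its caloric measure $\omega$ is the hitting distribution of $F$, and it is nonzero since $F\supset F_0$.

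Let $u$ be the Green function of $\Omega$, and let $u_k$ be that of $\R^2\setminus F_k$. Then $u\le u_{k+1}\le u_k$. The function $u_k$ vanishes continuously on $F_k$, except at lower endpoints of segments. For $S=\{x_0\}\times[s,s+r_k^2]\in\mathcal S_k$ put
$$Q(S)=[x_0-\tfrac12r_k,\,x_0+\tfrac12r_k]\times[s-r_k^2,\,s+2r_k^2],\qquad\mu(S)=\sup_{Q(S)}u_k,$$
and $f_{S,\pm}(t)=|\partial_xu_k(x_0\pm,t)|$. Define
$$\mathcal A_k=\sum_{S\in\mathcal S_k}\int_s^{s+r_k^2}\big(f_{S,+}^q+f_{S,-}^q\big)\,dt,\qquad\mathcal B_k=\sum_{S\in\mathcal S_k}r_k^{2-q}\mu(S)^q .$$
Distinct vertical lines carrying $k$-segments are at least $r_k$ apart, so Lemma \ref{half} applies on both sides of each $S$. Since $q<2$, part (a) shows that
\begin{equation}\label{AB}
\text{the term of }S\text{ in }\mathcal A_k\text{ is at most }C\text{ times its term in }\mathcal B_k .
\end{equation}

\textbf{Step 2. The recursion.} We claim that
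\begin{equation}\label{rec}
\mathcal A_{k+1}\le\theta\mathcal A_k+\rho\mathcal B_k,\qquad\mathcal B_{k+1}\le C_1\mathcal A_k+\rho\mathcal B_k,
\end{equation}
where $\rho=C(\delta^{1-q/2}+\varepsilon^{2-q})+C_\delta\,\varepsilon^q$. The constants $C$ and $C_1$ do not depend on $k,\delta,\varepsilon$, and $C_\delta$ does not depend on $k,\varepsilon$.

It is enough to compare one segment $S$ with its children. By scaling we may assume that $r_k=1$ and $S=\{0\}\times[0,1]$. Write $\mu=\mu(S)$ and $f_\pm=f_{S,\pm}$. Each time slot $[i\varepsilon^2,(i+1)\varepsilon^2]$ contains at most three children $S'$. Each of them satisfies $Q(S')\subset Q(S)$, so $\mu(S')\le\mu$. Except in the last two slots, Lemma \ref{half}(a) improves this to $\mu(S')\le C\mu\,(i+1)^{-1/2}$.

Consequently the children lying in $\{t\le2\delta\}$ or in the last two slots contribute to $\mathcal B_{k+1}$ at most
$$C\mu^q\varepsilon^{2-q}\Big(1+\sum_{0\le i<2\delta/\varepsilon^2}(i+1)^{-q/2}\Big)\le C\big(\varepsilon^{2-q}+\delta^{1-q/2}\big)\mu^q .$$
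By \eqref{AB}, the same bound holds for their contribution to $\mathcal A_{k+1}$.

For any other child $S'$ and any $t$ in its slot, Lemma \ref{half}(b) gives
$$\mu(S')\le C\varepsilon\big(f_+(t)+f_-(t)+C_\delta\,\mu\varepsilon\big).$$
Raise this to the power $q$, integrate over the slot, and sum. These children contribute to $\mathcal B_{k+1}$ at most $C_1\int_0^1(f_+^q+f_-^q)\,dt+C_\delta\,\varepsilon^q\mu^q$. This proves the second inequality in \eqref{rec}.

For the first, split $[2\delta,1]$ into periods $J=[t_J,\,t_J+P\varepsilon^2]$. By Lemma \ref{half}(b), in the box $0<x<(P^2+R)\varepsilon$, $t_J-R^2\varepsilon^2<t<t_J+P\varepsilon^2$ we have
$$u_{k+1}\le u_k\le c_J\,x,\qquad c_J=\inf_Jf_++C_\delta\,\mu\varepsilon .$$
Inside this box, $F_{k+1}$ consists of the right dashed wall only. So Proposition \ref{cell} applies to
$$z(x,t)=(c_J\varepsilon)^{-1}u_{k+1}\big((x+P^2)\varepsilon,\ t_J+\varepsilon^2t\big).$$
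It shows that, during $J$, the two sides of the right dashed wall and the right side of $S$ contribute to $\mathcal A_{k+1}$ at most
$$\theta_0\,c_J^q\,|J|\le\theta\int_Jf_+^q\,dt+C_\delta\,\varepsilon^q\mu^q|J| .$$
The left side is symmetric. Summing over $J$ completes the proof of \eqref{rec}.

\textbf{Step 3. Choice of the parameters.} Let $c=(1-\theta)/(2C_1)$ and $\theta_1=(1+\theta)/2$. Choose $\delta$, and then $\varepsilon$, so small that $(1+c)\rho\le c/2$. By \eqref{rec},
$$\mathcal A_{k+1}+c\,\mathcal B_{k+1}\le\theta_1\,(\mathcal A_k+c\,\mathcal B_k).$$
Define $\eta>0$ by $\theta_1=\varepsilon^{(q-1)\eta}$. Then $\mathcal B_k\le C\,r_k^{(q-1)\eta}$.

\textbf{Step 4. The dimension.} For $S=\{x_0\}\times J\in\mathcal S_k$ let $Q'(S)=[x_0-\frac14r_k,\,x_0+\frac14r_k]\times J$. Since $P^2\sum_{j>k}r_j\le r_k/4$, these boxes cover $F$. Test $\LL u=\omega$ against a cutoff function equal to $1$ on $Q'(S)$ and supported in $Q(S)$. As $u\le u_k$, this gives $\omega(Q'(S))\le Cr_k\,\mu(S)$. Hence
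\begin{equation}\label{moment}
\sum_{S\in\mathcal S_k}\omega(Q'(S))^q\le C\,r_k^{2q-2}\mathcal B_k\le C\,r_k^{(q-1)(2+\eta)} .
\end{equation}

Let $E$ be a Borel set with $\dim E<d<2+\eta$. For any $k_0$, cover $E$ by balls of radii $s_i\le r_{k_0}$ with $\sum s_i^d\le1$. At most $Cr_k^{-d}$ of these radii lie in $(r_{k+1},r_k]$. Each of the corresponding balls meets a bounded number of the boxes $Q'(S)$, $S\in\mathcal S_k$. By H\"older's inequality and \eqref{moment},
$$\omega(E)\le C\sum_{k\ge k_0}r_k^{(2+\eta-d)(q-1)/q}.$$
Letting $k_0\to\infty$ gives $\omega(E)=0$. This proves Theorem \ref{main2} for $n=1$.

For $n\ge2$, add $n-1$ free space variables $x'$ to $\Omega$. The caloric measure of the resulting domain is $\Gamma'(x',t)\,dx'\,d\omega(x,t)$, where $\Gamma'$ is the heat kernel of $\R^{n-1}$. Since $3\le t\le4$ on $F$, this measure is at most $C\,dx'\,d\omega$. Restrict $x'$ to a bounded set, and use the products of the boxes $Q'(S)$ with grid cubes of side $r_k$. For these products \eqref{moment} holds with $n+1+\eta$ in place of $2+\eta$, and the same covering argument applies. \qed

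\end{document}
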